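\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}
\DeclareMathOperator{\li}{Li}
\DeclareMathOperator{\qli}{QLi}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\crr}{cr}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Icsv}{I^{\mathrm{csv}}}
\newcommand{\Isv}{I^{\mathrm{sv}}}

\title{A Complete Functional Equation for Multiple Polylogarithms}
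\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Matveiakin and Rudenko conjectured that all functional equations of multiple polylogarithms follow from their equation for quadrangular polylogarithms. We prove this in every weight for equations with rational arguments over an algebraically closed field of characteristic zero, working modulo products and the quasi-shuffle relations. One three-term relation on $2n+3$ points suffices in weight $n$. It implies every identity among clean single-valued polylogarithms with rational functions as arguments, up to a constant. It also implies the decomposition relations of Kupers, Rudenko and Sierra, and hence all motivic relations over number fields.
\end{abstract}

\section{Introduction}

\subsection{Background and first definitions}

The \emph{multiple polylogarithms} (MPL's) of weight $n=n_1+\dots+n_k$ and depth $k$ are the series
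\begin{gather*}
\li_{n_1,\ldots,n_k}(a_1,\ldots,a_k):=\sum_{0<m_1<\cdots<m_k}\frac{a_1^{m_1}\cdots a_k^{m_k}}{m_1^{n_1}\cdots m_k^{n_k}} .
\end{gather*}
Write $I(x_0;x_1,\ldots,x_n;x_{n+1})$ for the iterated integral of the forms ${\rm d}t/(t-x_1),\ldots,{\rm d}t/(t-x_n)$ from $x_0$ to $x_{n+1}$, and $\{0\}^m$ for a string of $m$ zeros. Then
\begin{gather}\label{eq:LiI}
\li_{n_1,\ldots,n_k}(a_1,\ldots,a_k)=(-1)^kI\big(0;1,\{0\}^{n_1-1},a_1,\ldots,a_1\cdots a_{k-1},\{0\}^{n_k-1};a_1\cdots a_k\big).
\end{gather}

For applications to algebraic K-theory and to zeta values, the essential part of an identity among MPL's is what remains after discarding products of functions of lower weight. Charlton, Duhr and Gangl \cite{CDG} constructed real-analytic functions $\Icsv$, the \emph{clean single-valued polylogarithms}, for which these truncated identities hold exactly. The simplest examples come from multiplying two series. They are the \emph{quasi-shuffle relations} \cite{Gon01}, such as
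\begin{gather*}
\li_{1,1}(a,b)+\li_{1,1}(b,a)+\li_2(ab)=0\qquad\text{modulo products}.
\end{gather*}
This paper is about finding all the others.

\subsection{Complete sets of identities}

In weight two, every functional equation with rational arguments follows from the five-term relation. This is due to Wojtkowiak \cite{Woj} in one variable and to de Jeu \cite{deJeu} in general. In weight three the corresponding equation is Goncharov's 22-term relation \cite{Gon95}; see also \cite{KRS1}.

In higher weight, for want of an explicit list, the Lie coalgebra $\cL(F)$ of MPL's over a field $F$ is defined by a recursion which imposes all functional equations without exhibiting them \cite{Gon95,MR,CMRR}. As noted in \cite{Charlton}, explicit defining relations were not known even in weight four. There are two candidates.

The first comes from cluster algebras. Goncharov and Rudenko \cite{GR} based their proof of Zagier's conjecture in weight four on an equation attached to a heptagon, and analogues up to weight seven were found in \cite{CGR}. Rudenko \cite{Rud} then introduced the \emph{quadrangular polylogarithms} $\qli_n$ and expanded them in MPL's of cross-ratios. Matveiakin and Rudenko \cite{MR} showed that a symmetrised version satisfies
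\begin{gather}\label{eq:MR}
\sum_{0\le i_0<\cdots<i_{2r+1}\le N}(-1)^{i_0+\cdots+i_{2r+1}}\qli_n^{\rm sym}(z_{i_0},\ldots,z_{i_{2r+1}})=0,\qquad N\ge n+2 .
\end{gather}
After expansion in MPL's, this yields the equations of Abel, Kummer and Goncharov, and Gangl's 931-term relation for $\li_4$. They conjectured \cite[Section~1.3]{MR} that \emph{all} functional equations of MPL's follow from \eqref{eq:MR}.

The second comes from the homology of general linear groups. Kupers, Rudenko and Sierra \cite{KRS1} constructed a Lie coalgebra presented by their \emph{decomposition relations} and some elementary relations, which Aoki \cite{Aoki} showed to be redundant. Over a number field they identified it with the motivic Lie coalgebra \cite{KRS2}. We know of no published comparison of the two candidates in general weight, and of no published proof that either is complete over $\C$.

\subsection{The three-term relation and its consequences}\label{sec:main}

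Cut a convex polygon with vertices $0,1,\ldots,2n+1$ into $n$ quadrilaterals, which we call \emph{cells}. The vertices $p<i<j<q$ of a cell $c$ alternate in parity. We call $c$ \emph{even} or \emph{odd} according to the parity of $p$. The \emph{parent} of $c$ is the cell on the other side of $pq$; the cell with $(p,q)=(0,2n+1)$ has none. Given distinct points $z_0,\ldots,z_{2n+1}$, put
\begin{gather*}
\crr(c):=\bigg(\frac{(z_p-z_i)(z_j-z_q)}{(z_p-z_q)(z_j-z_i)}\bigg)^{(-1)^p}.
\end{gather*}
The quadrangular polylogarithm of weight $n$ on $2n+2$ points is
\begin{gather}\label{eq:series}
\qli_n(z_0,\ldots,z_{2n+1})=\sum_Q(-1)^{\#\{\text{even cells of }Q\}}\sum_{(m_c)}\ \prod_{c\in Q}\frac{\crr(c)^{m_c}}{m_c}.
\end{gather}
Here $Q$ runs over all quadrangulations. The positive integers $m_c$ increase from parent to child, strictly if the parent is even and weakly if it is odd. Thus \eqref{eq:series} is a finite combination of MPL's. Modulo products it satisfies the \emph{three-term relation}
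\begin{gather}\label{eq:three}
\qli_n(a,b,z_2,\ldots,z_{2n+1})+\qli_n(b,c,z_2,\ldots,z_{2n+1})-\qli_n(a,c,z_2,\ldots,z_{2n+1})=0 .
\end{gather}
For $n=1$ this is $\log x+\log y=\log xy$. For every $n\ge2$ it is a formal consequence of \eqref{eq:MR}, by Lemma~\ref{lem:MR}.

We regard MPL's of weight $n$ with arguments in $F$ as elements of the space $\cA_n(F)$ of formal symbols from \cite{CMRR}, recalled in Section~\ref{sec:cor}. A \emph{specialisation} of an identity is obtained by letting its variables depend rationally on a parameter $\eps$ and sending $\eps$ to $0$. Let $\cQ_n(F)\subset\cA_n(F)$ be the $\Q$-span of the specialisations of \eqref{eq:three} and of the quasi-shuffle relations.

\begin{Theorem}\label{thm:main}
Let $n\ge2$.
\begin{enumerate}
\item[$(1)$] If $F$ is algebraically closed of characteristic zero, then every relation among MPL's in $\cL_n(F)$ lies in $\cQ_n(F)$.
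\item[$(2)$] If $F$ is a number field, then every weight $n$ relation among MPL's in the Lie coalgebra of mixed Tate motives over $F$ lies in $\cQ_n(F)$.
\item[$(3)$] Let $K=\C(t_1,\ldots,t_r)$, $x_{k,j}\in K$ and $c_k\in\Q$. Suppose that
\begin{gather*}
\sum_kc_k\Icsv(x_{k,0};x_{k,1},\ldots,x_{k,n};x_{k,n+1})
\end{gather*}
is constant on a non-empty open subset of $\C^r$. Then the same combination of formal iterated integrals lies in $\cQ_n\big(\overline K\big)+\cA_n(\C)$. For $r=1$ one may replace $\overline K$ by $K$.
\end{enumerate}
\end{Theorem}

Part (1) is the conjecture of Matveiakin and Rudenko over these fields, with the quasi-shuffle relations taken as given. Part (2) relies on \cite{KRS1,KRS2}; the proofs of (1) and (3) do not.

The proof has two steps. First we send every second vertex of the polygon to infinity. All cross-ratios tend to $1$, and their first-order terms turn out to be the components of one fixed vector in varying bases. The limit of \eqref{eq:three} is then a linearity statement, from which the decomposition relations follow. Second, two applications of these relations lower the degree of any MPL with polynomial arguments.

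Section~\ref{sec:words} contains the linear algebra, and Section~\ref{sec:review} recalls formal and quadrangular polylogarithms. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}. Section~\ref{sec:examples} illustrates the argument in weight two.

\section{Words and simplices}\label{sec:words}

All fields have characteristic zero, and linear combinations have coefficients in $\Q$ unless stated otherwise. This section is an elementary account of some properties of the Steinberg correlators of \cite{CRR,KRS1}. In particular, the expansion in Corollary~\ref{cor:sigma}(3) is due to those papers. We give proofs because we need it in terms of quadrangulations.

\subsection{Shuffle and quasi-shuffle products}

Pair the words in an alphabet with each other so that they form an orthonormal basis. By Ree's theorem \cite[Theorem~3.1]{Reu}, a combination of words of length $n$ is orthogonal to all Lie polynomials if and only if it is a combination of shuffle products of non-empty words. We write $\sim$ for congruence modulo such products. The reverse of a word $w$ of length $n$ is congruent to $(-1)^{n-1}w$.

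A \emph{weighted letter} is a pair $[a,m]$ with $a\in F^\times$ and weight $m\ge1$. Put $[a,m]\cdot[b,l]:=[ab,m+l]$. The quasi-shuffle product of weighted words has the empty word $1$ as unit, and satisfies
\begin{gather*}
\lambda w\star\mu w'=\lambda(w\star\mu w')+\mu(\lambda w\star w')+(\lambda\cdot\mu)(w\star w')
\end{gather*}
for letters $\lambda$, $\mu$. We also put $\lambda\cdot(\mu w):=(\lambda\cdot\mu)w$ and $\lambda\cdot1:=0$.

\subsection{The tensor of a simplex}

Let $V$ be an $n$-dimensional vector space over $F$. A \emph{simplex} is a tuple $u=(u_0,\ldots,u_n)$ in $V$ such that $u_1-u_0,\ldots,u_n-u_0$ is a basis. We write $L_{rs}$ for the line spanned by $u_s-u_r$. Label the vertices $0,1,\ldots,2n+1$ of the polygon, in this order, by
\begin{gather}\label{eq:labels}
b_n,\ u_n,\ b_{n-1},\ u_{n-1},\ \ldots,\ b_0,\ u_0 .
\end{gather}
For the moment the $b_k$ are only names. The labels of a cell $c$ read $b_k,u_r,b_l,u_s$ in cyclic order, and we put $L(c):=L_{rs}$.

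Every $v\in V$ can be written as
\begin{gather}\label{eq:v}
v=\sum_{k=0}^nv_k(u_k-u_{k+1}),\qquad u_{n+1}:=u_0,
\end{gather}
with $v_k\in F$ unique up to a common shift. We call $v$ \emph{general for $u$} if the $v_k$ are distinct. This excludes finitely many hyperplanes.

\begin{Lemma}\label{lem:components}
For every quadrangulation $Q$ we have $V=\bigoplus_{c\in Q}L(c)$. If $c$ has labels $b_k,u_r,b_l,u_s$, the component of $v$ in $L(c)$ is $(v_l-v_k)(u_s-u_r)$.
\end{Lemma}

\begin{proof}
Put $\chi(i)=1$ if $u_i$ is on the same side of the diagonal $b_kb_l$ as $u_s$, and $\chi(i)=0$ otherwise. Let $\varphi_c$ be the linear form with $\varphi_c(u_i-u_j)=\chi(i)-\chi(j)$. The diagonal lies inside $c$, so $\varphi_c$ vanishes on the lines of all other cells, while $\varphi_c(u_s-u_r)=1$. Hence the $n$ lines are independent. Finally, \eqref{eq:v} gives $\varphi_c(v)=v_l-v_k$.
\end{proof}

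Let $\mathcal W(V)$ be the span of the words $[L_1|\cdots|L_n]$ whose letters are lines with direct sum $V$. An ordering $c_1,\ldots,c_n$ of the cells of $Q$ is \emph{admissible} if each cell comes after its parent. Define
\begin{gather*}
\sigma(u):=\sum_Q(-1)^{\#\{\text{odd cells of }Q\}}\sum_{\text{admissible orderings}}[L(c_1)|\cdots|L(c_n)]\in\mathcal W(V).
\end{gather*}

Exactly one quadrangulation has a given vertex in all its cells. For the vertex $u_0$ all these cells are even. For the vertex $u_n$ only the cell without a parent is even. In both cases there is one admissible ordering. So the parts of $\sigma(u)$ which use only edges at $u_0$, respectively only edges at $u_n$, are
\begin{gather}\label{eq:fans}
[L_{0n}|\cdots|L_{02}|L_{01}]\qquad\text{and}\qquad(-1)^{n-1}[L_{n0}|L_{n1}|\cdots|L_{n,n-1}] .
\end{gather}

\begin{Definition}
We call $\Xi\in\mathcal W(V)$ \emph{integrable} if the following holds. Take a Lie monomial containing a bracket $[L,M]$ of two distinct lines. Keep everything else fixed, and let $M$ run over all lines other than $L$ in the plane $L+M$. Then the pairings of $\Xi$ with the resulting monomials, almost all of which vanish, add up to zero.
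\end{Definition}

\begin{Lemma}\label{lem:integrable}
The tensor $\sigma(u)$ is integrable.
\end{Lemma}

\begin{proof}
For $1\le i<n$, let $\partial_i$ replace the letters $L|M$ in positions $i$, $i+1$ by the plane $L+M$ tensored with the formal difference $(M)-(L)$. It suffices to prove $\partial_i\sigma(u)=0$. Indeed, the coefficient of $(L)$ in this identity gives the required vanishing for $[L,M]$ placed between any two fixed words.

If $c_i$ is not the parent of $c_{i+1}$, exchanging them gives another admissible ordering, and the two contributions cancel. Otherwise the two cells form a hexagon. Keep all other cells and their positions fixed. Each of the three quadrangulations of the hexagon then occurs once, and the parities of the other cells do not change. Let $u_r$, $u_s$, $u_t$ be the odd-numbered vertices of the hexagon, in the order \eqref{eq:labels}. According to the parity of its first vertex, the hexagon contributes
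\begin{gather*}
[L_{rt}|L_{st}]-[L_{rt}|L_{rs}]+[L_{st}|L_{rs}]\qquad\text{or}\qquad[L_{rs}|L_{st}]-[L_{rt}|L_{st}]+[L_{rt}|L_{rs}].
\end{gather*}
The three lines lie in one plane, and $\partial_i$ kills both expressions.
\end{proof}

For a non-zero linear form $y\in V^*$, let $\pi_y\colon\mathcal W(V)\to\mathcal W(V)$ delete every word that has a letter contained in $\ker y$.

\begin{Lemma}\label{lem:unique}
If $\Xi$ is integrable and $\pi_y\Xi\sim0$, then $\Xi\sim0$.
\end{Lemma}

\begin{proof}
We show that $\Xi$ is orthogonal to every multilinear Lie monomial in $n$ independent lines. We use induction on the number $m$ of these lines that lie in $H=\ker y$. The case $m=0$ is the hypothesis.

Let $m>0$. Some line is not in $H$, and we may assume that the monomial is left-normed and starts with that line. Let $M$ be its first letter lying in $H$. This letter is bracketed with a monomial in lines outside $H$. By the Jacobi identity we get a sum of monomials, each containing a bracket $[L,M]$ with $L\not\subset H$. The plane $L+M$ meets $H$ only in $M$. Integrability therefore expresses the pairing with such a monomial through monomials having $m-1$ lines in $H$.
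\end{proof}

\begin{Corollary}\label{cor:sigma}
Let $u$ be a simplex.
\begin{enumerate}
\item[$(1)$] $\sigma(u_0,\ldots,u_n)\sim\sigma(u_n,u_0,\ldots,u_{n-1})$.
\item[$(2)$] For $0<p<n$ we have $\sum_w\sigma(u_0,w)\sim0$, where $w$ runs over the shuffles of $(u_1,\ldots,u_p)$ with $(u_{p+1},\ldots,u_n)$.
\item[$(3)$] Write $\pi_y\sigma(u)=\sum_wm_ww$. For a word $w=[L_1|\cdots|L_n]$ in this sum, choose $e_i\in L_i$ with $y(e_i)=1$, and put $u^w:=(0,e_n,\ldots,e_1)$. Then $\sigma(u)\sim\sum_wm_w\sigma(u^w)$.
\end{enumerate}
\end{Corollary}

\begin{proof}
Apply Lemmas~\ref{lem:integrable} and~\ref{lem:unique}, and compute the projections by \eqref{eq:fans}. For (1), let $\ker y$ be parallel to the facet opposite $u_n$, and reverse a word. For (2), use the facet opposite $u_0$; the projection is then a shuffle product. For (3), note that $\pi_y\sigma(u^w)=w$.
\end{proof}

\section{Review of formal and quadrangular polylogarithms}\label{sec:review}

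\subsection{Correlators and specialisation}\label{sec:cor}

We follow \cite[Section~2]{CMRR}. For $n\ge2$, the space $\cA_n(F)$ is spanned by \emph{correlators} $\Cor(x_0,\ldots,x_n)$ with $x_i\in F$. They are invariant under cyclic permutations and under simultaneous substitutions $x_i\mapsto ax_i+b$ with $a\neq0$, and
\begin{gather*}
\Cor(0,0,\ldots,0)=\Cor(1,0,\ldots,0)=0 .
\end{gather*}
No other relations are imposed. We put $\cA_1(F)=F^\times\otimes\Q$, where $\Cor(x_0,x_1)$ is the class of $x_1-x_0$, or zero if $x_0=x_1$. Iterated integrals are defined by
\begin{gather*}
I(x_0;x_1,\ldots,x_n;x_{n+1}):=\Cor(x_1,\ldots,x_{n+1})-\Cor(x_0,\ldots,x_n),
\end{gather*}
and $\li_{n_1,\ldots,n_k}$ by \eqref{eq:LiI}. The space $\cA(F)=\bigoplus_n\cA_n(F)$ is a Lie coalgebra with cobracket
\begin{gather}\label{eq:delta}
\delta\Cor(x_0,\ldots,x_n)=\sum_{j\bmod n+1}\ \sum_{i=1}^{n-1}\Cor(x_j,\ldots,x_{j+i})\wedge\Cor(x_j,x_{j+i+1},\ldots,x_{j+n}).
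\end{gather}
On iterated integrals this is Goncharov's coproduct modulo products.

For $a\in F$ there is a morphism of Lie coalgebras $\Sp_{t\to a}\colon\cA(F(t))\to\cA(F)$. If $m$ is the least order at $a$ of the differences $x_i-x_0$, then
\begin{gather}\label{eq:Sp}
\Sp_{t\to a}\Cor(x_0,\ldots,x_n)=\Cor(0,c_1,\ldots,c_n),\qquad c_i=\frac{x_i-x_0}{(t-a)^m}\bigg|_{t=a}.
\end{gather}
When the values $x_i(a)$ are finite and not all equal, this is plain substitution.

Finally, $\cL_n(F):=\cA_n(F)/\cR_n(F)$. Here $\cR_1=0$, and for $n\ge2$ the space $\cR_n(F)$ is spanned by the elements
\begin{gather}\label{eq:R}
\Sp_{t\to0}\alpha-\Sp_{t\to1}\alpha,\qquad\alpha\in\cA_n(F(t)),\qquad\delta\alpha=0\ \text{ in }\ {\textstyle\bigwedge^2}\cL(F(t)).
\end{gather}
The cobracket descends to $\cL(F)$.

The graded dual of $\cA(F)$ is a Lie algebra. So a Lie polynomial $\ell$ of degree $n$ in homomorphisms $F^\times\to\Q$ defines a linear form on $\cA_n(F)$, which factors through $\cL_n(F)$. The values $\ell(\alpha)$ make up the \emph{symbol} of $\alpha$ modulo products. Vanishing of the symbol is preserved by field extensions and by $\Sp$.

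\subsection{Quadrangular polylogarithms}

Extend $\li([a_1,n_1]\cdots[a_k,n_k]):=\li_{n_1,\ldots,n_k}(a_1,\ldots,a_k)$ linearly. The series \eqref{eq:series} corresponds to the following recursion, which is Rudenko's arborification. Put $T_{p,p+1}:=1$. For odd $q-p\ge3$ put
\begin{gather}\label{eq:T}
T_{p,q}:=\sum_{c=(p,i,j,q)}\begin{cases}-\lambda_cU_c,&p\text{ even},\\ \lambda_cU_c+\lambda_c\cdot U_c,&p\text{ odd},\end{cases}
\qquad\begin{aligned}\lambda_c&:=[\crr(c),1],\\ U_c&:=T_{p,i}\star T_{i,j}\star T_{j,q},\end{aligned}
\end{gather}
where $p<i<j<q$ alternate in parity. From now on
\begin{gather*}
\qli_n(z_0,\ldots,z_{2n+1}):=\li(T_{0,2n+1})\in\cA_n(F).
\end{gather*}
The words of length $n$ in $T_{0,2n+1}$ are the words $\lambda_{c_1}\cdots\lambda_{c_n}$ of the admissibly ordered quadrangulations, with the signs in \eqref{eq:series}.

We need two known identities, both valid for framed mixed Hodge--Tate structures modulo products. The first is the quasi-shuffle relation \cite{Gon01}
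\begin{gather}\label{eq:stuffle}
\li(w\star w')=0,
\end{gather}
for non-empty words $w$, $w'$ whose letters $[a,m]$ have $a\neq1$. The second is the quadrangulation formula \cite[Theorem~1.2]{Rud}, see also \cite{MR}. With our choice of overall sign it reads
\begin{gather}\label{eq:quadr}
\qli_n(z_0,\ldots,z_{2n+1})=\sum_{e_0,\ldots,e_n\in\{0,1\}}(-1)^{e_0+\cdots+e_n}\Cor(z_{e_0},z_{2+e_1},\ldots,z_{2n+e_n}).
\end{gather}
It makes \eqref{eq:three} evident. We use these results only through the fact that the left-hand sides of \eqref{eq:three} and \eqref{eq:stuffle} have vanishing symbol when their variables are independent. In particular, \eqref{eq:quadr} is not among the relations that we assume.

Equation \eqref{eq:MR} involves polygons of all sizes. About those we only need the rule by which $\qli_n$ and $\qli_n^{\rm sym}$ determine each other. With signs normalised to fit \eqref{eq:MR}, it is
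\begin{gather}\label{eq:sym}
\qli_n(z_0,\ldots,z_{2r+1})=\sum_{\varnothing\ne S\subseteq\{0,\ldots,r\}}(-1)^{|S|}\qli_n^{\rm sym}\big((z_{2s},z_{2s+1})_{s\in S}\big).
\end{gather}

\begin{Lemma}\label{lem:MR}
For any functions related by \eqref{eq:sym}, the relation \eqref{eq:three} is an integer combination of instances of \eqref{eq:MR} with $n+2\le N\le2n+2$.
\end{Lemma}

\begin{proof}
Rename the points of \eqref{eq:three} as $z_0,\ldots,z_{2n+2}$, starting with $a$, $b$, $c$. Take commuting variables $h_0,\ldots,h_{2n+1}$ and put $h_{[i,j)}:=h_i\cdots h_{j-1}$. Define a linear map on the span of the square-free monomials by $\Phi(1)=0$ and
\begin{gather*}
\Phi\big(h_{[i_0,i_1)}\cdots h_{[i_{2r},i_{2r+1})}\big):=\qli_n^{\rm sym}(z_{i_0},\ldots,z_{i_{2r+1}}),\qquad i_0<\cdots<i_{2r+1}.
\end{gather*}
Equation \eqref{eq:MR} for a subsequence $z_{j_0},\ldots,z_{j_N}$ says that $\Phi$ kills $\prod_{s<N}\big(1-h_{[j_s,j_{s+1})}\big)$.

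Put $q_J:=\prod_{j\in J}(1-h_j)$. Given $J=\{j_0<\cdots<j_{N-1}\}$ with $N\ge n+2$, take $j_N=j_{N-1}+1$. The product above equals $q_J$ plus terms $\pm q_{J'}$, where $J'\ne J$ meets every interval $[j_s,j_{s+1})$. Such a set $J'$ has at least $N$ elements, and a larger sum than $J$. Descending induction on the sum gives $\Phi(q_J)=0$ whenever $|J|\ge n+2$.

Now take $J=\{0,1,3,5,\ldots,2n+1\}$. Since $(1-h_0)(1-h_1)=(1-h_0)+(1-h_1)-(1-h_0h_1)$, formula \eqref{eq:sym} turns $\Phi(q_J)=0$ into \eqref{eq:three}.
\end{proof}

\subsection{The space of consequences}

\begin{Definition}
For $n\geq2$, the space $\cQ_n(F)$ is spanned by the elements $\Sp_{\eps\to0}R$. Here $R\in\cA_n(F(\eps))$ is the left-hand side of \eqref{eq:three} at distinct points of $F(\eps)$, or of a relation \eqref{eq:stuffle} of weight $n$ over $F(\eps)$. We write $\equiv$ for congruence modulo $\cQ_n$.
\end{Definition}

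\begin{Lemma}\label{lem:Q}
Elements of $\cQ_n(F)$ have vanishing symbol. For $a\in F$ we have $\Sp_{t\to a}\cQ_n(F(t))\subseteq\cQ_n(F)$.
\end{Lemma}

\begin{proof}
Each $R$ arises from the case of independent variables by specialising one variable at a time. At each stage this is plain substitution, because every correlator has an entry $1$ and another entry which is $0$ or the first argument $a_1\ne1$. This proves the first claim.

For the second, take $a=0$. Write a non-zero $f\in F(t,\eps)$ as $\eps^m(f_0(t)+O(\eps))$, with $f_0=t^l(c+O(t))$ and $c\neq0$. For large $M$ we have $f\big(t,t^M\big)=t^{mM+l}(c+O(t))$. Apply this to the finitely many non-zero functions and differences that occur in a given $R$. For large $M$ the substitution $\eps=t^M$ gives a relation of the same kind over $F(t)$, and \eqref{eq:Sp} shows that $\Sp_{t\to0}\Sp_{\eps\to0}R=\Sp_{t\to0}\big(R|_{\eps=t^M}\big)$.
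\end{proof}

\section{Completeness of the three-term relation}\label{sec:proof}

\subsection{Degenerations}

For $g_1,\ldots,g_n\in F$, not all zero, put
\begin{gather*}
\Gamma(g_1,\ldots,g_n):=\Cor(0,\,g_1,\,g_1+g_2,\,\ldots,\,g_1+\cdots+g_n).
\end{gather*}
Consider a word of weight $n$ over $F(\eps)$ whose arguments $a_i$ have limits in $F^\times$. Two rules follow from \eqref{eq:LiI} and \eqref{eq:Sp}.
\begin{enumerate}
\item[(S1)] If the word has length less than $n$, or if $a_1$ does not tend to $1$, then $\Sp_{\eps\to0}\li$ is computed by replacing each $a_i$ by its limit.
\item[(S2)] If $a_i=1+\eps g_i+O\big(\eps^2\big)$ with the $g_i$ not all zero, then
\begin{gather*}
\Sp_{\eps\to0}\li_{1,\ldots,1}(a_1,\ldots,a_n)=(-1)^n\Gamma(g_1,\ldots,g_n).
\end{gather*}
\end{enumerate}
In (S2) the second correlator of the iterated integral tends to $\Cor(0,1,\ldots,1)=0$.

\begin{Lemma}\label{lem:additive}
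Fix $0<p<n$. The sum of $\Gamma$ over the shuffles of $(g_1,\ldots,g_p)$ with $(g_{p+1},\ldots,g_n)$ is independent of $(g_1,\ldots,g_n)\neq0$ modulo $\cQ_n(F)$.
\end{Lemma}

\begin{proof}
Specialise \eqref{eq:stuffle} with the letters $\big[1+\eps g_i+\eps^2,1\big]$. By (S2), the words of length $n$ give the stated sum up to sign. By (S1), the shorter words give an element independent of the $g_i$.
\end{proof}

Let $0\ne x\in V^*$ and $v\in V$. If $v=v^{(1)}+\cdots+v^{(n)}$ with $0\ne v^{(i)}\in L_i$, put
\begin{gather*}
\Gamma_{x,v}[L_1|\cdots|L_n]:=\Gamma\big(x\big(v^{(1)}\big),\ldots,x\big(v^{(n)}\big)\big).
\end{gather*}
The arguments are not all zero, since the $v^{(i)}$ form a basis. By Lemma~\ref{lem:components}, $\Gamma_{x,v}\sigma(u)$ is defined when $v$ is general for $u$. A congruence $\Xi\sim0$ holds separately for each underlying set of lines. So Lemma~\ref{lem:additive} gives
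\begin{gather}\label{eq:kills}
\Gamma_{x,v}\Xi\equiv\Gamma_{x',v}\Xi\qquad\text{if }\ \Xi\sim0,
\end{gather}
for all non-zero $x$, $x'$, whenever both sides are defined.

For the next two lemmas, let $v$ be general for $u$, and shift the $v_k$ in \eqref{eq:v} so that none is zero. Let $x\in V^*$ have distinct values $x_i=x(u_i)$, and put $b_k:=1/(\eps v_k)$.

\begin{Lemma}\label{lem:infinity}
There is an element $\kappa_n\in\cA_n(\Q)$, depending only on $n$, such that
\begin{gather*}
\Sp_{\eps\to0}\qli_n(b_n,x_n,b_{n-1},x_{n-1},\ldots,b_0,x_0)=\Gamma_{x,v}\sigma(u)+\kappa_n .
\end{gather*}
\end{Lemma}

\begin{proof}
A cell of either parity with labels $b_k,u_r,b_l,u_s$ has cross-ratio
\begin{gather*}
\frac{(b_k-x_r)(b_l-x_s)}{(b_k-x_s)(b_l-x_r)}=1-\eps(v_l-v_k)(x_s-x_r)+O\big(\eps^2\big).
\end{gather*}
By Lemma~\ref{lem:components}, the coefficient of $-\eps$ is the value of $x$ on the component of $v$ in $L(c)$. Apply (S2) to the words of length $n$ in $T_{0,2n+1}$. The factor $(-1)^n$ converts the sign in \eqref{eq:series} into the sign in $\sigma(u)$, and $\Gamma$ is unchanged when all its arguments change sign. By (S1), the shorter words give a fixed combination of elements $\li_{n_1,\ldots,n_k}(1,\ldots,1)$.
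\end{proof}

\begin{Lemma}\label{lem:ladder}
If $x_n'\in F$ is different from $x_0,\ldots,x_n$, then
\begin{gather*}
\Sp_{\eps\to0}\qli_n(x_n',x_n,b_{n-1},x_{n-1},\ldots,b_0,x_0)=\Cor(x_0,\ldots,x_n)-\Cor(x_0,\ldots,x_{n-1},x_n').
\end{gather*}
\end{Lemma}

\begin{proof}
Call the arguments $z_0,\ldots,z_{2n+1}$, and translate so that $z_0=x_n'=0$. The cross-ratio of a cell $(0,i,j,q)$ tends to $z_i/z_q\ne1$. That of every other cell tends to $1$. Each word in $T_{0,2n+1}$ begins with a letter of the first kind. By (S1) we may therefore replace all letters by their limits, which we indicate by a bar.

For $p\ge1$, the element $\overline T_{p,p+2m+1}$ depends only on $m$ and on the parity of $p$. Call it $E_m$ for even $p$ and $O_m$ for odd $p$. With $e=[1,1]$, recursion \eqref{eq:T} says that the series $E=\sum E_m$ and $O=\sum O_m$ satisfy
\begin{gather}\label{eq:EO}
E=1-e(E\star O\star E),\qquad O=1+e(O\star E\star O)+e\cdot(O\star E\star O).
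\end{gather}
We claim that $E_m$ is $(-1)^m$ times the word $e\cdots e$ of length $m$, and that $O_m$ is the sum of all words of weight $m$ in the letters $[1,l]$. The words in these letters form the algebra of quasi-symmetric functions. In it the proposed $(-1)^mE_m$ and $O_m$ are the elementary and the complete symmetric functions, so they satisfy $E\star O=1$. They then solve \eqref{eq:EO}, whose solution is unique.

For $p=0$ the recursion reads
\begin{gather*}
\overline T_{0,q}=-\sum_{i\text{ odd}}[z_i/z_q,1]\bigg(\overline T_{0,i}\star\sum_{j\text{ even},\ i<j<q}\overline T_{i,j}\star\overline T_{j,q}\bigg).
\end{gather*}
The inner sum is the part of $O\star E=1$ of weight $(q-i-2)/2$, so only $i=q-2$ contributes. Hence
\begin{gather*}
\overline T_{0,2n+1}=(-1)^n[x_1/x_0,1][x_2/x_1,1]\cdots[x_n/x_{n-1},1].
\end{gather*}
By \eqref{eq:LiI} its image under $\li$ is $\Cor(x_0,\ldots,x_n)-\Cor(0,x_0,\ldots,x_{n-1})$.
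\end{proof}

\subsection{Linearity and the decomposition relations}

Write $\Cor(x(u)):=\Cor(x(u_0),\ldots,x(u_n))$.

\begin{Proposition}\label{prop:key}
Let $v$ be general for $u$. Then the class of
\begin{gather*}
\Psi(x):=\Cor(x(u))-\Gamma_{x,v}\sigma(u)
\end{gather*}
modulo $\cQ_n(F)$ is independent of the non-zero linear form $x$.
\end{Proposition}

\begin{proof}
Regard $\Psi$ as a translation-invariant function of the tuple $(x_0,\ldots,x_n)=x(u)$. Consider first tuples with distinct entries. Specialise \eqref{eq:three} with $(a,b,c)=(b_n,x_n',x_n)$ and remaining points $b_{n-1},x_{n-1},\ldots,b_0,x_0$. Lemma~\ref{lem:infinity} evaluates the first and third terms, and Lemma~\ref{lem:ladder} the second. The constants $\kappa_n$ cancel, and we obtain
\begin{gather*}
\Psi(x_0,\ldots,x_{n-1},x_n)\equiv\Psi(x_0,\ldots,x_{n-1},x_n').
\end{gather*}

The vector $v$ is also general for every cyclic rotation of $u$. By Corollary~\ref{cor:sigma}(1) and \eqref{eq:kills}, rotating $u$ does not change the class of $\Psi(x)-\Psi(x')$. So we may alter any one entry. Any two tuples with distinct entries are joined by such alterations, through a third tuple that shares no value with either. Thus the class of $\Psi$ is constant on these tuples.

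Now let $x\ne0$ be arbitrary. Over $F(t)$, the case just proved compares the tuple $(x_i+it)_{0\le i\le n}$ with $(0,1,\ldots,n)$. Apply $\Sp_{t\to0}$ and Lemma~\ref{lem:Q}. The specialisation is plain substitution, because no correlator in $\Psi(x)$ has all its entries equal.
\end{proof}

\begin{Corollary}\label{cor:linear}
Let $u^{(j)}$ be finitely many simplices in $V$ with $\sum_jm_j\sigma\big(u^{(j)}\big)\sim0$. Then the class of $\sum_jm_j\Cor\big(x\big(u^{(j)}\big)\big)$ modulo $\cQ_n(F)$ is independent of $x\neq0$.
\end{Corollary}

\begin{proof}
Since $F$ is infinite, some $v$ is general for all the $u^{(j)}$. Add up Proposition~\ref{prop:key} with the coefficients $m_j$, and use \eqref{eq:kills}.
\end{proof}

\begin{Proposition}\label{prop:decomposition}
The following relations hold modulo $\cQ_n(F)$.
\begin{enumerate}
\item[$(1)$] For $0<p<n$ we have $\sum_w\Cor(x_0,w)\equiv0$, where $w$ runs over the shuffles of $(x_1,\ldots,x_p)$ with $(x_{p+1},\ldots,x_n)$.
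\item[$(2)$] Write $\sigma(u)=\sum m_{e_1,\ldots,e_n}[L_{e_n}|\cdots|L_{e_1}]$, where the $e_k$ are pairs of indices. Let $x,y\in F^{n+1}$, neither with all entries equal. For $e=\{i,j\}$ with $y_i\ne y_j$, put $s_e:=(x_i-x_j)/(y_i-y_j)$. Then
\begin{gather}\label{eq:dec}
\Cor(x_0,\ldots,x_n)-\Cor(y_0,\ldots,y_n)\equiv\sum m_{e_1,\ldots,e_n}\Cor(0,s_{e_1},\ldots,s_{e_n}),
\end{gather}
where terms containing an undefined $s_e$ are omitted.
\end{enumerate}
\end{Proposition}

\begin{proof}
Apply Corollary~\ref{cor:linear} to parts (2) and (3) of Corollary~\ref{cor:sigma}. Relation (1) is trivial if all $x_i$ are equal. Otherwise compare $x$ with the form given by $(1,0,\ldots,0)$, for which all terms vanish. For (2), compare $x$ with $y$, and use $\Cor(y(u^w))=\Cor(0,1,\ldots,1)=0$.
\end{proof}

\begin{Remark}\label{rem:KRS}
The decomposition relation of \cite[Theorem~C.a]{KRS1} has the shape \eqref{eq:dec}, with coefficients taken from the symbol of the generic correlator. Write that symbol in the letters $L_{ij}$ in place of $x_i-x_j$. It is integrable, since in weight two \eqref{eq:delta} is a cyclic sum over the sides of a triangle. By \eqref{eq:delta} again, its part using only the letters $L_{0i}$ is $[L_{01}|\cdots|L_{0n}]$. By \eqref{eq:fans} and Lemma~\ref{lem:unique}, it is congruent to the reverse of $\sigma(u)$. So, modulo the shuffle relations (1), relation \eqref{eq:dec} is the decomposition relation of Kupers, Rudenko and Sierra.
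\end{Remark}

\subsection{Reduction of the degree}

In this subsection $F$ is algebraically closed. Induction on the degree is classical for the dilogarithm, cf.\ \cite{DS,Woj}. In higher weight we first make the arguments monic and then remove a root from each.

\begin{Proposition}\label{prop:degree}
Modulo $\cQ_n(F(t))$, the space $\cA_n(F(t))$ is spanned by $\cA_n(F)$ and the correlators $\Cor(t,z_1,\ldots,z_n)$ with $z_i\in F$.
\end{Proposition}

\begin{proof}
After rescaling, the entries $x_i$ of a correlator are polynomials of degree at most $d$. We use induction on $d$, the case $d=0$ being clear.

Let $y_i$ be the coefficient of $t^d$ in $x_i$. If all $y_i$ are equal, a translation lowers the degree. Otherwise apply \eqref{eq:dec} over $F(t)$ to $x$ and $y$. The term $\Cor(y_0,\ldots,y_n)$ is constant, and each $s_e$ that occurs is a monic polynomial of degree $d$. So it suffices to treat $\Cor(0,p_1,\ldots,p_n)$ with all $p_i$ monic of degree $d$.

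Choose a root $z_i\in F$ of each $p_i$, and apply \eqref{eq:dec} to
\begin{gather*}
x=(0,p_1,\ldots,p_n),\qquad y=(0,t-z_1,\ldots,t-z_n).
\end{gather*}
By affine invariance, the correlator of $y$ is $\Cor(t,z_1,\ldots,z_n)$. The entries $s_e$ on the right are
\begin{gather*}
\frac{p_i}{t-z_i}\qquad\text{and}\qquad\frac{p_i-p_j}{z_j-z_i}\quad(z_i\ne z_j).
\end{gather*}
All of them are polynomials of degree at most $d-1$, so the induction hypothesis applies.
\end{proof}

For $z\in F$, let $\nu_z\colon F(t)^\times\to\Q$ be the order of vanishing at $z$.

\begin{Proposition}\label{prop:constant}
Suppose that $\alpha\in\cA_n(F(t))$ is killed by every Lie polynomial of degree $n$ in the $\nu_z$. Then $\alpha\equiv\beta$ modulo $\cQ_n(F(t))$ for some $\beta\in\cA_n(F)$. Moreover, $\Sp_{t\to a}\alpha\equiv\beta$ modulo $\cQ_n(F)$ for every $a\in F$.
\end{Proposition}

\begin{proof}
By Proposition~\ref{prop:degree} we have $\alpha\equiv\beta+\sum_wm_w\Cor(t,w)$, where $\beta\in\cA_n(F)$ and the $w$ are words of length $n$ in the alphabet $F$. A Lie polynomial $\ell$ in the $\nu_z$ kills the subcoalgebra $\cA(F)$. Up to terms with a factor in $\cA(F)$, formula \eqref{eq:delta} gives
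\begin{gather*}
\delta\Cor(t,z_1,\ldots,z_n)=\sum_{i=1}^{n-1}\Cor(t,z_1,\ldots,z_i)\wedge\Cor(t,z_{i+1},\ldots,z_n).
\end{gather*}
By induction on the degree, $\ell(\Cor(t,w))$ is therefore the coefficient of the word $w$ in $\ell$. Since $\ell$ kills $\alpha$ and, by Lemma~\ref{lem:Q}, also $\cQ_n(F(t))$, the combination $\sum m_ww$ is orthogonal to all Lie polynomials. It is thus a combination of shuffle products, and Proposition~\ref{prop:decomposition}(1) gives $\alpha\equiv\beta$. The last assertion follows from Lemma~\ref{lem:Q}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

(1) Let $\alpha$ be as in \eqref{eq:R}. A Lie polynomial of degree $n\ge2$ is a sum of brackets, so it kills $\alpha$. Proposition~\ref{prop:constant} gives $\Sp_{t\to0}\alpha\equiv\Sp_{t\to1}\alpha$. Hence $\cR_n(F)\subseteq\cQ_n(F)$.

\medskip
(2) By \cite[Theorem~C.a]{KRS1}, the weight $n$ part $\mathcal G_n(F)$ of the Goncharov Lie coalgebra is presented by correlators subject to translation invariance, cyclic symmetry, the shuffle relations and the decomposition relations. Proposition~\ref{prop:decomposition} and Remark~\ref{rem:KRS} give a map $\mathcal G_n(F)\to\cA_n(F)/\cQ_n(F)$ which preserves correlators. For a number field, the motivic realisation of $\mathcal G_n(F)$ is an isomorphism \cite[Theorem~A]{KRS2}. So a combination of correlators that vanishes motivically vanishes in $\mathcal G_n(F)$, and hence lies in $\cQ_n(F)$.

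\medskip
(3) Let $\alpha\in\cA_n(K)$ be the formal combination, and suppose first that $r=1$. We use two facts from \cite[Section~4]{CDG} about the single-valued iterated integrals $\Isv$. Their holomorphic differential is given by the same formula as the differential of $I$. Modulo products of such functions of lower weight, $\Icsv$ equals $\Isv$ for odd $n$ and $-{\rm i}\Isv$ for even $n$.

Work on a small disc with centre $t_0$ that avoids all singularities, and put $H_w(t):=I(t_0;w;t)$ for words $w$ in the singular points. By the first fact and induction on the weight, each $\Isv$ of weight $n$ with our arguments has an expansion
\begin{gather*}
\sum_{|w|\le n}f_wH_w(t)
\end{gather*}
with antiholomorphic coefficients $f_w$. The coefficients with $|w|=n$ are constants, and they form the symbol of $I$ modulo constant letters. The expansion is unique, because the $H_w$ are holomorphic and linearly independent over $\C$. For a product of functions of lower weight, the part of length $n$ is a shuffle product.

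By the second fact, the hypothesis therefore says that the symbol of $\alpha$ modulo constant letters is a complex combination of shuffle products. So all Lie polynomials in the $\nu_z$ kill $\alpha$, and Proposition~\ref{prop:constant} applies with $F=\C$.

For $r>1$, let $k\subset\C$ be a countable field containing ${\rm i}$ and the coefficients of all arguments. Choose a point of the open set whose first $r-1$ coordinates are algebraically independent over $k$. This embeds $F=\overline{k(t_1,\ldots,t_{r-1})}$ in $\C$. The argument above shows that $\alpha\in\cA_n(F(t_r))$ satisfies the hypothesis of Proposition~\ref{prop:constant}. Hence $\alpha\equiv\Sp_{t_r\to a}\alpha$ modulo $\cQ_n\big(\overline K\big)$ for all $a\in k$.

Choose $a$ so that the hyperplane $t_r=a$ meets the open set, no argument has a pole along it, and no non-zero difference of arguments vanishes on it identically. Then $\Sp_{t_r\to a}\alpha$ is obtained by substitution, and it satisfies the hypothesis in $r-1$ variables. Induction on $r$ completes the proof.\qed

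\begin{Remark}
The theorem leaves three questions open. We use \eqref{eq:MR} for $N$ up to $2n+2$, and we do not know whether $N=n+2$ suffices in general. We do not treat identities whose arguments are arbitrary algebraic functions; already in weight two this leads to the rigidity conjecture for indecomposable $K_3$. Finally, our derivations pass through MPL's of depth $n$, so they do not decide which non-trivial equations involve $\li_n$ alone.
\end{Remark}

\section{Examples in weight two}\label{sec:examples}

\begin{Example}[the three-term and five-term relations]
Abbreviate the cross-ratio of the cell $(p,i,j,q)$ by $\crr_{pijq}$. A hexagon has three quadrangulations, and
\begin{gather*}
\qli_2(z_0,\ldots,z_5)=\li_{1,1}(\crr_{0125},\crr_{2345})-\li_{1,1}(\crr_{0145},\crr_{1234})+\li_{1,1}(\crr_{0345},\crr_{0123}).
\end{gather*}
So \eqref{eq:three} is a relation among nine values of $\li_{1,1}$. The corresponding tensor is
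\begin{gather*}
\sigma(u)=[L_{02}|L_{01}]-[L_{02}|L_{12}]+[L_{01}|L_{12}],
\end{gather*}
and \eqref{eq:dec} becomes
\begin{gather}\label{eq:five}
\Cor(x_0,x_1,x_2)-\Cor(y_0,y_1,y_2)\equiv\Cor(0,s_{01},s_{02})-\Cor(0,s_{12},s_{02})+\Cor(0,s_{12},s_{01}).
\end{gather}
Since $\Cor(x_0,x_1,x_2)=-\li_2\big((x_2-x_1)/(x_0-x_1)\big)$, this is the five-term relation.
\end{Example}

\begin{Example}[one step of the degree reduction]
In the proof of Proposition~\ref{prop:degree}, take $p_1=t^2$ and $p_2=t^2-1$, with roots $z_1=0$ and $z_2=1$. Then $s_{01}=t$, $s_{02}=t+1$ and $s_{12}=1$, and \eqref{eq:five} reads
\begin{gather*}
\li_2\big(t^{-2}\big)\equiv\li_2\big(t^{-1}\big)+\li_2\big({-}t^{-1}\big)-\li_2(-t)+\li_2(1-t).
\end{gather*}
Cyclic symmetry and Proposition~\ref{prop:decomposition}(1) give $\li_2(1-a)\equiv\li_2\big(a^{-1}\big)\equiv-\li_2(a)$. The right-hand side is therefore congruent to $2\li_2\big(t^{-1}\big)+2\li_2\big({-}t^{-1}\big)$, and we recover the duplication formula.
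\end{Example}

\end{document}
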